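\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\newtheorem{Prop}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Defn}[Lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
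\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fq}{\mathfrak q}

\begin{document}

\title{Isogeny cutoffs over global function fields and the Frey--Mazur conjecture at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.\ }
Let $K$ be a global function field of characteristic $p$. We prove that a semistable abelian variety $A$ over $K$ is determined up to isogeny, among semistable abelian varieties, by the group scheme $A[p^m]$, where $m$ depends only on $K$ and on the dimension of $A$. This is a global form of the boundedness of Traverso's isogeny cutoff. It is also the $p$-primary part of the Frey--Mazur conjecture for semistable abelian varieties of every dimension over $K$. We prove as well a uniform lifting theorem for homomorphisms between truncations. The global isomorphism numbers are unbounded, but they are bounded for the abelian varieties that admit no purely inseparable cover.

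\section{Introduction}

Let $K$ be a global function field of characteristic $p$ and genus $\gamma$. Let $A$ be a semistable abelian variety over $K$. By a theorem of de Jong \cite{dJ}, the $p$-divisible group of $A$ determines the isogeny class of $A$. Two invariants measure how much of the $p$-divisible group is needed. The \emph{isogeny cutoff} $b_A$ is the infimum of the positive integers $m$ such that every semistable abelian variety $B$ over $K$ with $B[p^m]\cong A[p^m]$ is isogenous to $A$. The \emph{isomorphism number} $n_A$ is defined in the same way, with the isogeny required to have degree prime to $p$.

For a $p$-divisible group over an algebraically closed field, the corresponding numbers are bounded in terms of its height. They are the subject of Traverso's conjectures \cite{Tr}, and the best bounds were found by Nicole and Vasiu \cite{NV} and by Lau, Nicole, and Vasiu \cite{LNV}. In that setting there are finitely many isogeny classes of given height, and any two members of a class are joined by an isogeny of bounded degree. Over $K$ both facts fail. We show that isogeny cutoffs remain bounded, and that inseparability is the only obstruction to bounding isomorphism numbers.

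\subsection*{Isogeny cutoffs}

\begin{Thm}\label{Th-cutoff}
For each $g$ there exists an integer $m=m(K,g)$ with the following property. If $A$ and $B$ are semistable abelian varieties of dimension $g$ over $K$ and the $K$-group schemes $A[p^m]$ and $B[p^m]$ are isomorphic, then $A$ and $B$ are isogenous over $K$.
\end{Thm}

\noindent
The proof is completed in Section \ref{Se-cutoff}. Nothing is assumed about $p$, the conductors, the Newton polygons, the monodromy groups, or the Kodaira--Spencer maps.

The Frey--Mazur conjecture predicts that a torsion subgroup of large enough order determines an elliptic curve over a given number field up to isogeny. For elliptic curves over complex function fields it was proved by Bakker and Tsimerman \cite{BT}. Sajadi \cite{Sa} has recently proved it for non-isotrivial semistable elliptic curves over function fields of any characteristic, for torsion of order prime to the characteristic. In higher dimension, the related uniform boundedness of torsion over function fields of characteristic zero is due to Looper and Yap \cite{LY}; see also \cite{GG}. These results concern \'etale group schemes. In Theorem \ref{Th-cutoff} the group scheme $A[p^m]$ is not \'etale, and it may have no non-zero geometric point.

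\subsection*{Lifting of homomorphisms}

Let $\bar K$ be an algebraic closure of $K$ and let $G_K=\Aut(\bar K/K)$. We write $T_pA=\varprojlim A[p^n](\bar K)$. Its rank is the \emph{$p$-rank} of $A$. Over an algebraically closed field, \cite[Cor.~1.7]{LNV} answers Zink's question on which endomorphisms of a truncation lift to the whole $p$-divisible group. Here is a global counterpart.

\begin{Thm}\label{Th-lift}
For each $g$ there exists an integer $e=e(K,g)\ge0$ with the following property. Let $A$ and $B$ be semistable abelian varieties over $K$ of dimension at most $g$, let $n\ge1$, and let
$$
f:A[p^{n+e}](\bar K)\to B[p^{n+e}](\bar K)
$$
be a $G_K$-equivariant homomorphism. Then there exists $\psi\in\Hom(A,B)[1/p]$ which maps $T_pA$ into $T_pB$ and agrees with $f$ on $T_pA/p^nT_pA=A[p^n](\bar K)$.
\end{Thm}

\noindent
In particular, every $G_K$-equivariant map $T_pA\to T_pB$ comes from $\Hom(A,B)\otimes\QQ_p$. That much can also be deduced from \cite{dJ} and Tsuzuki's minimal slope theorem \cite{Ts}; see \cite{DA}. We do not use these results. The point of Theorem \ref{Th-lift} is that $e$ is independent of $A$ and $B$.

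Call $A$ \emph{primitive} if every purely inseparable isogeny $A'\to A$ over $K$ is an isomorphism. For example, an elliptic curve whose $j$-invariant is not a $p$-th power in $K$ is primitive.

\begin{Cor}\label{Co-primitive}
Let $A$, $B$, and $e$ be as in Theorem \ref{Th-lift}, and assume that $A$ is primitive. A homomorphism of $K$-group schemes $A[p^n]\to B[p^n]$ is induced by a homomorphism $A\to B$ if and only if it extends to a homomorphism $A[p^{n+e}]\to B[p^{n+e}]$. In particular, $n_A\le e+1$.
\end{Cor}

\noindent
Without primitivity, $n_A$ is unbounded even on the isogeny class of one elliptic curve (Example \ref{Ex}). For the factors of positive $p$-rank, congruences between Frobenius traces already suffice. Let $a_v(A)$ be the trace of Frobenius of the reduction of $A$ at a good place $v$.

\begin{Thm}\label{Th-traces}
For each $g$ there exists an integer $m=m(K,g)$ with the following property. Let $A$ and $B$ be semistable abelian varieties over $K$ of dimension at most $g$ such that $a_v(A)\equiv a_v(B)\bmod p^m$ for all but finitely many $v$. Then each simple abelian variety of positive $p$-rank over $K$ has the same multiplicity as an isogeny factor of $A$ and of $B$.
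\end{Thm}

\noindent
These three results are proved in Section \ref{Se-hom}.

\subsection*{Heights and endomorphism rings}

Let $h(A)$ be the degree of the Hodge bundle of $A$, and let $s(A)$ be the degree of its reduced divisor of bad reduction. Frobenius twists show that $h(A)$ is not bounded in terms of $s(A)$. Our first step is to remove the excess height without changing the Galois module $T_pA$.

\begin{Thm}\label{Th-height}
For each semistable abelian variety $A$ of dimension $g$ over $K$ there exists a purely inseparable isogeny $A'\to A$ over $K$ such that
$$
h(A')\le g(g+1)p^g\max\{0,\,2\gamma-2+s(A)\}.
$$
\end{Thm}

\noindent
For elliptic curves a sharper inequality is due to Szpiro \cite{Sz}, and in characteristic zero the analogue is due to Deligne \cite{De2}. Finiteness up to $p$-power isogeny over a fixed open curve is studied in \cite{BST}. Our proof, in Section \ref{Se-height}, uses the relation between Harder--Narasimhan filtrations and subgroups of height one that was developed by R\"ossler \cite{Ro} and Yuan \cite{Yu}.

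Let $\delta(A)$ be the exponent of the discriminant group of the trace form on $\End(A)$ (Definition \ref{De-delta}). The second step is a version of Coleman's finiteness conjecture for endomorphism rings which includes the prime $p$.

\begin{Thm}\label{Th-end}
For each $g$ there exists an integer $d=d(K,g)\ge1$ such that each semistable abelian variety $A$ over $K$ of dimension at most $g$ admits a purely inseparable isogeny $A'\to A$ over $K$ for which $\delta(A')$ divides $d$.
\end{Thm}

\noindent
We refer to Section \ref{Se-end} for the proof. By Theorem \ref{Th-height}, a sequence of counterexamples gives curves in a Siegel modular variety whose number of cusps is comparable to their degree. A dimension count in an $\ell$-adic tower compares their monodromy with that of their Zariski closure (Section \ref{Se-cusps}). It follows that the endomorphisms of a non-zero factor extend, up to isogeny, to the Zariski closure. This bounds their discriminant at every prime, including $p$. The dimension count is a form of Runge's method, as used on modular curves in \cite{BP}. It is close to Brunebarbe's construction of sections which vanish on the boundary of level covers \cite{Br}. The passage to a limit of monodromy groups is in the spirit of \cite{CT}.

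Every Galois-stable lattice in $T_pA\otimes\QQ$ is the Tate module of an abelian variety as in Theorem \ref{Th-end}. Tate's graph argument \cite{Ta} then gives Theorem \ref{Th-lift}. The factors of $p$-rank zero are invisible in $T_pA$, and for them we use the lifting theorem of \cite{LNV}.

If one considers only abelian varieties all of whose simple factors have a place of bad reduction, then the constants $m$, $e$, and $d$ above depend only on $p$, $g$, and $\gamma$. We do not obtain explicit values for them. The proofs use the semistability of both $A$ and $B$, and we do not treat additive reduction.

\bigskip
{\it Terminology.}
Homomorphisms and subgroup schemes are defined over the base field. An isogeny is \emph{purely inseparable} if its kernel is infinitesimal; it then induces an isomorphism on $T_p$. The dual of $A$ is $A^t$. We write $k=\bar\FF_p$ and fix an odd prime $\ell\ne p$.

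\section{Preliminaries}\label{Se-prelim}

Let $C$ be the smooth projective curve with function field $K$. Degrees are taken over its field of constants. A semistable abelian variety $A$ over $K$ extends to a semi-abelian scheme $\cA$ over $C$. Its Hodge bundle is $\omega_A=(\Lie\cA)^\vee$, and $h(A)=\deg\omega_A$. Semistability and the set $S_A$ of bad places are invariant under isogeny. We use the following standard results.

\smallskip
(P1) We have $h(A^t)=h(A)\ge0$. Over $K$ there are only finitely many semistable abelian varieties of given dimension and bounded height. See \cite[Chs.~IX, XI, XII]{MB} and \cite[Ch.~V]{FC}.

\smallskip
(P2) For an abelian variety $A$ over a field of characteristic $p$, the variety $(A\times A^t)^4$ has a principal polarization (Zarhin; see \cite[Ch.~IX]{MB}). All geometric endomorphisms of $A$ are defined over the field of $\ell$-torsion points \cite{Si}.

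\smallskip
(P3) Over a finitely generated field of characteristic $p$, the Galois module $V_\ell A$ is semisimple and its commutant is $\End(A)\otimes\QQ_\ell$ (Tate, Zarhin, Mori; see \cite[Ch.~XII]{MB}).

\smallskip
(P4) At a place of bad semistable reduction, inertia acts on $V_\ell A$ through $\ZZ_\ell(1)$. A generator acts as $1+N$ with $N\ne0$ and $N^2=0$. The image of $N$ is the rational Tate module of the maximal torus of the special fibre \cite{Gr}.

\smallskip
(P5) The moduli scheme $\cM$ over $k$ of principally polarized abelian varieties of given dimension with level $\ell$ structure has a smooth projective compactification $\bar\cM$. Its boundary $\Delta=\sum\Delta_j$ has simple normal crossings. The universal abelian scheme extends to a semi-abelian scheme, which is abelian exactly over $\cM$. A power of the determinant $\lambda$ of its Hodge bundle $\omega$ is the pull-back of an ample bundle on the minimal compactification. The first de Rham cohomology extends to an extension of $\omega^\vee$ by $\omega$ on which the Gauss--Manin connection has logarithmic poles. See \cite[Chs.~IV--VI]{FC}.

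\begin{Lemma}\label{Le-lattice}
Each $G_K$-stable lattice $T\subset T_pA\otimes\QQ$ is the image of $T_pA'$ under a quasi-isogeny $A'\to A$ over $K$.
\end{Lemma}

\begin{proof}
After scaling we have $p^nT_pA\subseteq T\subseteq T_pA$ for some $n$. The Galois module $T/p^nT_pA$ defines a subgroup of the maximal \'etale quotient of $A[p^n]$. Let $G\subseteq A[p^n]$ be its inverse image. The isogeny $A/G\to A$ induced by $p^n$ has the required property.
\end{proof}

Let $A$ be an abelian variety over any field of characteristic $p$, and let $R=\End(A)$. The trace on $V_\ell A$ defines a non-degenerate integral form $\tr(xy)$ on $R$. Let $R^\vee\subset R_\QQ$ be the dual lattice. Every order which contains $R$ is contained in $R^\vee$.

\begin{Defn}\label{De-delta}
We denote by $\delta(A)$ the exponent of $R^\vee/R$. For an integer $d\ge1$, a central idempotent $\varepsilon\in R_\QQ$ is \emph{$d$-bounded} if $d\varepsilon R^\vee\subseteq R$.
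\end{Defn}

\begin{Lemma}\label{Le-delta}
(a) If $A\to A'$ is an isogeny whose kernel is killed by $d$, then $\delta(A')$ divides $d^2\delta(A)$.

\smallskip
(b) Let $\varepsilon$ be $d$-bounded. Then $d\varepsilon\in R$. Let $A_1$ and $A_2$ be the images of $d\varepsilon$ and $d(1-\varepsilon)$. The kernel of the isogeny $A_1\times A_2\to A$ is killed by $d$, we have $\Hom(A_1,A_2)=0$, and $\delta(A_1)$ divides $d$.
\end{Lemma}

\begin{proof}
(a) The isogeny identifies $R'=\End(A')$ with an order of $R_\QQ$ which contains $dR$. Hence $dR'^\vee\subseteq R^\vee$, and $d^2\delta(A)R'^\vee\subseteq dR\subseteq R'$.

(b) We have $1\in R^\vee$, so $d\varepsilon\in R$. This endomorphism is $d$ on $A_1$ and $0$ on $A_2$, so $d$ kills $A_1\cap A_2$. As $\varepsilon$ is central, $\Hom(A_1,A_2)=0$. The order $R_1=\End(A_1)$ of $\varepsilon R_\QQ$ contains $\varepsilon R$. Thus $R_1^\vee\subseteq R^\vee\cap\varepsilon R_\QQ$, and $dR_1^\vee\subseteq R\cap\varepsilon R_\QQ\subseteq R_1$.
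\end{proof}

\section{Heights of purely inseparable covers}\label{Se-height}

In this section we prove Theorem \ref{Th-height}. Let $A$ be semistable of dimension $g$ over $K$. We write $\Omega=\Omega^1_C(\log S_A)$ and $\chi=\max\{0,\deg\Omega\}$. A superscript $(p)$ denotes pull-back by the absolute Frobenius.

\subsection{Isogenies of height one}

A subgroup $Q\subset A$ killed by Frobenius is determined by its restricted Lie algebra. The saturation $\fq\subseteq\Lie\cA$ of $\Lie Q$ is stable under the $p$-operation, so it defines a finite flat subgroup $\mathcal Q\subset\cA$. The quotient $\cB=\cA/\mathcal Q$ is the semi-abelian model of $B=A/Q$. The factorization $\cA\to\cB\to\cA^{(p)}$ of Frobenius gives an exact sequence of finite flat groups of height one
$$
0\to\mathcal Q\to\Ker F_\cA\to\Ker F_\cB\to\mathcal Q^{(p)}\to0.
$$
It induces an exact sequence $0\to\fq\to\Lie\cA\to\Lie\cB\to\fq^{(p)}\to0$ of vector bundles. Therefore
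\begin{equation}\label{Eq-height}
h(B)-h(A)=-(p-1)\deg\fq=\frac{p-1}{p}\deg\Ker(\omega_B\to\omega_A).
\end{equation}

Let $H=H^1_{\rm dR}(A/K)$, with its Gauss--Manin connection $\nabla$. This is the contravariant Dieudonn\'e crystal of $A[p]$. It contains the generic fibre $\omega_K$ of $\omega_A$. The map $F:H^{(p)}\to H$ has kernel $\omega_K^{(p)}$, and $V:H\to H^{(p)}$ has image $\omega_K^{(p)}$. The restriction of $V$ to $\omega_K$ extends to a map $\omega_A\to\omega_A^{(p)}$, the transpose of the $p$-operation. Let $\theta:\omega_K\to(H/\omega_K)\otimes\Omega^1_K$ be the Kodaira--Spencer map.

\begin{Lemma}\label{Le-log}
The map $\theta$ extends to a map $\omega_A\to\omega_{A^t}^\vee\otimes\Omega$, and $\nabla$ maps its kernel into $\omega_A\otimes\Omega$.
\end{Lemma}

\begin{proof}
Both assertions pass to direct factors, so by (P2) we can assume that $A$ is principally polarized. By (P4), the cover of $C_k$ which trivializes $A[\ell]$ is tame, and it is \'etale outside $S_A$. The sheaves $\Omega$, $\omega_A$, and $\omega_{A^t}$ commute with pull-back to this cover. There the assertions follow from (P5).
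\end{proof}

\begin{Lemma}\label{Le-descent}
Let $W\subseteq\omega_K$ be a subspace which is stable under $\nabla$ and satisfies $V(W)\subseteq W^{(p)}$. Then there exists an isogeny $u:A'\to A$, with kernel killed by Frobenius, such that $W$ is the kernel of $u^*$ on $\omega_K$.
\end{Lemma}

\begin{proof}
By \cite[Thm.~3.2]{Ka}, the $p$-curvature of $\nabla$ is $\pm(F\otimes1)\circ\theta^{(p)}\circ V$. As $\theta(W)=0$, it vanishes on $W$. By Cartier descent, $W=W_0^{(p)}$ with its canonical connection, and the horizontal map $V:W\to W^{(p)}$ is the pull-back of a linear map $W_0\to W_0^{(p)}$. The transpose of this map makes $W_0^\vee$ the restricted Lie algebra of a commutative group scheme $Q$ killed by Frobenius. The Dieudonn\'e crystal of $Q$ is $W$, with $F=0$ and with the given $\nabla$ and $V$ \cite[Sect.~4.3]{BBM}.

The inclusion $W\subseteq H$ commutes with $\nabla$, $F$, and $V$. Over a field with a $p$-basis, the Dieudonn\'e functor on finite commutative group schemes of $p$-power order is fully faithful \cite[Thm.~4.1.1]{BM}. Thus the inclusion comes from a homomorphism $f:A[p]\to Q$. It is an epimorphism, as one sees over $\bar K$.

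Let $A'=A/\Ker f$ and let $u:A'\to A$ be induced by $p$. Then $\Ker u\cong Q$ and $u(A'[p])=\Ker f$. By exactness of the Dieudonn\'e functor, the kernel of $u^*$ on $H$ is $W$.
\end{proof}

\subsection{A cover of least height}

We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder--Narasimhan slopes. By \cite[Thm.~3.1]{Su}, applied to the semistable subquotients, a vector bundle $\mathcal E$ of rank at most $g$ on $C$ satisfies
\begin{equation}\label{Eq-Sun}
\begin{aligned}
\mu_{\max}(\mathcal E^{(p)})&\le p\,\mu_{\max}(\mathcal E)+(g-1)\chi,\\
\mu_{\min}(\mathcal E^{(p)})&\ge p\,\mu_{\min}(\mathcal E)-(g-1)\chi.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{Th-height}]
Heights are non-negative integers. Thus we can assume that $h(A')\ge h(A)$ for every purely inseparable isogeny $A'\to A$.

We first show that
\begin{equation}\label{Eq-dual}
\mu_{\max}(\omega_{A^t}^\vee)\le g\chi.
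\end{equation}
Let $\fq$ be the maximal destabilizing subbundle of $\omega_{A^t}^\vee$, and suppose that its slope $\mu$ exceeds $g\chi$. By \eqref{Eq-Sun} we have $\mu_{\min}(\fq^{(p)})>\mu$. Hence the $p$-operation $\fq^{(p)}\to\omega_{A^t}^\vee$ is zero, and $\fq$ defines a subgroup $Q\subset A^t$ killed by both Frobenius and Verschiebung. The dual isogeny $(A^t/Q)^t\to A$ is then purely inseparable. By (P1) and \eqref{Eq-height}, its source has height $h(A)-(p-1)\deg\fq<h(A)$. This contradiction proves \eqref{Eq-dual}.

Now let $0\subset\cW_1\subset\dots\subset\cW_r=\omega_A$ be the Harder--Narasimhan filtration, with slopes $\mu_1>\dots>\mu_r$. Put $m_i=\max\{0,\mu_i\}$ and $m_{r+1}=0$. We claim that
\begin{equation}\label{Eq-gap}
m_i\le p\,m_{i+1}+(g+1)\chi\qquad(1\le i\le r).
\end{equation}
Suppose that this fails for some $i$. By \eqref{Eq-Sun} and \eqref{Eq-dual}, the number $\mu_{\min}(\cW_i)=\mu_i$ is then positive and exceeds all slopes of the three bundles
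$$
\omega_{A^t}^\vee\otimes\Omega,\qquad(\omega_A/\cW_i)\otimes\Omega,\qquad(\omega_A/\cW_i)^{(p)}.
$$
So $\cW_i$ has no non-zero map to any of them. By Lemma \ref{Le-log}, the first vanishing shows that $\nabla\cW_i\subseteq\omega_A\otimes\Omega$. The second then shows that $\cW_i$ is stable under $\nabla$. The third shows that $V(\cW_i)\subseteq\cW_i^{(p)}$. Lemma \ref{Le-descent} and \eqref{Eq-height} now give a purely inseparable isogeny $A'\to A$ with
$$
h(A')=h(A)-\frac{p-1}p\deg\cW_i<h(A).
$$
This contradiction proves \eqref{Eq-gap}. Hence $m_1\le(g+1)p^g\chi$, and $h(A)\le gm_1$.
\end{proof}

\section{Curves with many cusps}\label{Se-cusps}

Let $\bar\cM$ be as in (P5). In this section we fix a sequence of morphisms $x_n:C_n\to\bar\cM$ from smooth projective connected curves over $k$, whose images meet $\cM$. Let $Y_n$ be the corresponding abelian variety over $k(C_n)$. Its bad places are called \emph{cusps}. We assume that the number $s_n$ of cusps is positive and that
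\begin{equation}\label{Eq-ratio}
\deg x_n^*\lambda\le\kappa s_n
\end{equation}
for a constant $\kappa$. We pass to subsequences several times without changing the notation.

\subsection{The limit variety}

Choose a minimal closed subset of $\bar\cM$ which contains $x_n(C_n)$ for infinitely many $n$, and keep only these $n$. This subset is irreducible and of positive dimension. Let $X$ be its normalization, and let $X^\circ\subset X$ be the smooth locus of the inverse image of $\cM$. After finitely many terms are discarded, each $x_n$ lifts to a map $C_n\to X$ whose image meets $X^\circ$. We still call it $x_n$, and we put $C_n^\circ=x_n^{-1}(X^\circ)$. By minimality:
\begin{equation}\label{Eq-generic}
\text{a proper closed subset of $X$ contains $x_n(C_n)$ for only finitely many $n$.}
\end{equation}

Let $\cY$ be the abelian scheme over $X^\circ$. Let $T$ be the $\ell$-adic Tate module of a geometric fibre, let $V=T\otimes\QQ$, and let $\Pi\subset\GL(T)$ be the image of $\pi_1(X^\circ)$. We choose paths which identify $T_\ell Y_n$ with $T$, and we denote by $H_n\subseteq\Pi$ the image of $\pi_1(C_n^\circ)$.

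Each element of $\Pi$ is congruent to $1$ modulo $\ell$, so its eigenvalues generate a torsion-free group. Hence the Zariski closures of $\Pi$ and of $H_n$ are connected. They are semisimple by \cite[1.3.9 and 3.4.13]{De1}. Let $\fg$ be the Lie algebra of the Zariski closure of $\Pi$.

Let $\Pi(i)$ be the kernel of $\Pi\to\GL(T/\ell^iT)$, and put $G_i=\Pi/\Pi(i)$. Let $X_i\to X$ be the normalization of $X$ in the corresponding $G_i$-cover of $X^\circ$. Let $C_{n,i}\to C_n$ be the normalization of $C_n$ in the pull-back of this cover to $C_n^\circ$. The curve $C_{n,i}$ may be disconnected. It maps equivariantly to $X_i$.

\subsection{Types of cusps}

We fix a generator of $\ZZ_\ell(1)$. It gives a generator of each tame inertia group below. Let $y\in C_n$ be a cusp. Its \emph{type} is the pair $(a,Z)$, where $a=(a_j)$ lists the multiplicities at $y$ of the divisors $x_n^*\Delta_j$, and where $Z$ is the connected component containing $x_n(y)$ of the inverse image of $\bigcap_{a_j>0}\Delta_j$ in $X$.

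\begin{Lemma}\label{Le-type}
Let $(a,Z)$ be the type of some cusp, and let $Z_i\subset X_i$ be the inverse image of $Z$. There exists a locally constant map $\tau_i:Z_i\to G_i$ with the following properties.

\smallskip
(a) It is equivariant for conjugation, and its image is a single conjugacy class.

\smallskip
(b) If a point of $C_{n,i}$ lies over a cusp of type $(a,Z)$ and has image $z\in Z_i$, then its inertia generator is $\tau_i(z)$.

\smallskip\noindent
In particular, the inertia generators of all cusps of this type are conjugate in $\Pi$.
\end{Lemma}

\begin{proof}
Let $\bar\cM_i$ be the normalization of $\bar\cM$ in the $\GL(T/\ell^iT)$-torsor of trivializations of the $\ell^i$-torsion. There is an equivariant map $X_i\to\bar\cM_i$. The monodromy group of this torsor is an $\ell$-group, so the torsor is tame along $\Delta$.

By Abhyankar's lemma, each strict local ring of $\bar\cM_i$ is a ring of invariants of the cover obtained by extracting roots of the local equations of the $\Delta_j$. Thus a point $z$ above $\Delta_j$ lies on exactly one irreducible component of the inverse image of $\Delta_j$. The inertia generator $\sigma_j(z)$ of that component is therefore locally constant in $z$, and it is equivariant. The same local description shows that the $\sigma_j(z)$ commute. It also shows that an arc with multiplicities $a_j$ has inertia generator $\prod_j\sigma_j(z)^{a_j}$ at a point mapping to $z$.

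Let $\tau_i$ be the pull-back of this product to $Z_i$. Then (b) holds. As $Z$ is connected and $X=X_i/G_i$, the group $G_i$ permutes the connected components of $Z_i$ transitively. So the values of $\tau_i$ form one $G_i$-orbit, which lies in $G_i$ by (b). This proves (a). The last assertion follows from the compactness of $\Pi$.
\end{proof}

We fix an ample divisor $L$ on $X$.

\begin{Lemma}\label{Le-many}
After passing to a subsequence, there exist a type $(a,Z)$ and a number $c>0$ such that each $C_n$ has at least $c\deg x_n^*L$ cusps of type $(a,Z)$.
\end{Lemma}

\begin{proof}
By (P5), the pull-back of $\lambda$ to $X$ is big. Thus $c_1\lambda-L$ is linearly equivalent to an effective divisor for some $c_1>0$. By \eqref{Eq-ratio} and \eqref{Eq-generic} we have $\deg x_n^*L\le c_1\kappa s_n$ for large $n$. As $L$ is ample, it follows that $\deg x_n^*\Delta\le c_2s_n$ for a constant $c_2$. Hence at least half of the cusps of $C_n$ satisfy $\sum a_j\le2c_2$. Only finitely many types satisfy this inequality, and the lemma follows.
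\end{proof}

From now on $(a,Z)$ is this type, and $\tau=1+N\in\Pi$ is the inertia generator at one cusp of this type.

\subsection{A lower bound for monodromy}

Let ${\rm vol}$ be the Haar probability measure on $\Pi$.

\begin{Prop}\label{Pr-Runge}
There exists $\eta>0$ with the following property. If an open subgroup $U\subseteq\Pi$ contains $H_n$ for infinitely many $n$, then
$$
{\rm vol}\{\sigma\in\Pi\mid\sigma\tau\sigma^{-1}\in U\}\ge\eta.
$$
\end{Prop}

\begin{proof}
Let $X'$ be the normalized blow-up of $X$ along $Z$, and let $E$ be the Cartier divisor on $X'$ defined by the ideal of $Z$. Choose $b$ such that $bL$ and $L'=bL-E$ are globally generated on $X'$ and $L'$ is ample. Choose an integer $t>b/c$. With $r=\dim X$, we put
$$
\eta=\frac{L'^{\,r}}{r\,t\,(t+1)^{r-1}\,(L'^{\,r-1}\cdot E)}.
$$

Let $\beta$ be the volume in the statement, and suppose that $\beta<\eta$. Choose $i$ with $\Pi(i)\subseteq U$. Let $\pi:\tilde X\to X'$ be the normalization in the function field of $X_i$, and put $\tilde L=\pi^*L'$. By Lemma \ref{Le-type} we can write $\pi^*E=E'+E''$, where $E'$ and $E''$ are effective Cartier divisors with disjoint supports and $E'$ is the part on which $\tau_i$ takes values in $U/\Pi(i)$. Each point of $\pi^*E$ lies on exactly $\beta|G_i|$ of the divisors $\sigma^*E'$ with $\sigma\in G_i$. Hence $\sum_\sigma\sigma^*E'=\beta|G_i|\,\pi^*E$, and
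\begin{equation}\label{Eq-small}
\tilde L^{r-1}\cdot E'=\beta\,|G_i|\,(L'^{\,r-1}\cdot E).
\end{equation}

We count the sections of $m\tilde L$ which vanish on $tmE'$. For $0\le j<tm$ we have
$$
\cO_{E'}(m\tilde L-jE')=\cO_{E'}(m\tilde L-j\pi^*E).
$$
The divisor $tmL'+jE=(tm-j)L'+jbL$ is globally generated. A general section of it therefore embeds this sheaf in $\cO_{E'}((t+1)m\tilde L)$. Filtering by the order of vanishing along $E'$ and using \eqref{Eq-small}, we get
\begin{align*}
h^0(\tilde X,m\tilde L-tmE')
&\ge h^0(\tilde X,m\tilde L)-tm\,h^0(E',(t+1)m\tilde L)\\
&=\frac{|G_i|\,L'^{\,r}}{r!}\Big(1-\frac\beta\eta\Big)m^r+o(m^r).
\end{align*}
Thus $m(\tilde L-tE')$ has a non-zero section for some $m>0$.

By \eqref{Eq-generic} there is an $n$ such that $H_n\subseteq U$ and such that $x_n(C_n)$ is not contained in the image of the zero locus of this section. Let $\tilde C$ be a connected component of $C_{n,i}$ whose stabilizer is the image of $H_n$, and let $\nu$ be its degree over $C_n$. The curve $\tilde C$ maps to $\tilde X$, and
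$$
t\deg(E'|_{\tilde C})\le\deg(\tilde L|_{\tilde C})\le\nu b\deg x_n^*L.
$$
All inertia groups of $\tilde C\to C_n$ lie in $U/\Pi(i)$. By Lemma \ref{Le-type} (b), every point of $\tilde C$ above a cusp of type $(a,Z)$ therefore maps to $E'$. Near $E'$ the divisors $E'$ and $\pi^*E$ coincide. So each such cusp contributes at least $\nu$ to $\deg(E'|_{\tilde C})$, and
$$
\deg(E'|_{\tilde C})\ge\nu c\deg x_n^*L.
$$
As $\deg x_n^*L>0$, we obtain $tc\le b$. This contradicts the choice of $t$.
\end{proof}

Let $\fj\subseteq\fg$ be the linear span of the $\Pi$-conjugates of $N$. It is an ideal of $\fg$, hence semisimple. Let $\cC\subseteq\End(V)$ be its commutant.

\begin{Cor}\label{Co-commutant}
After passing to a subsequence, we have $\End(Y_n)\subset\cC$ for all $n$.
\end{Cor}

\begin{proof}
By a diagonal argument we can assume that, for each $i$, the group $H_n\Pi(i)$ equals a fixed group $U_i$ for all large $n$. The $U_i$ decrease; let $H$ be their intersection. Each element of $H$ is a limit of elements $h_n\in H_n$. By Proposition \ref{Pr-Runge}, the set
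$$
P=\{\sigma\in\Pi\mid\sigma\tau\sigma^{-1}\in H\}
$$
has volume at least $\eta$.

An analytic function on $\Pi$ which vanishes on a set of positive measure vanishes on a non-empty open set. Such an open set is Zariski dense in $\Pi$, because the Zariski closure of $\Pi$ is connected. Applying this to linear forms in $\sigma N\sigma^{-1}$, we see that the elements $\sigma N\sigma^{-1}$ with $\sigma\in P$ span $\fj$. Thus the commutant of $H$ lies in $\cC$.

There is a $\Pi$-stable decomposition $\End(V)=\cC\oplus[\fj,\End(V)]$. Suppose that $H_n$ fixes a vector of norm $1$ in the second summand for infinitely many $n$. A limit point of these vectors is non-zero and fixed by $H$, which is impossible. Hence the commutant of $H_n$ lies in $\cC$ for large $n$.
\end{proof}

\section{Endomorphism rings}\label{Se-end}

\subsection{Endomorphisms of the limit family}

We keep the notation of Section \ref{Se-cusps}. Let $\varepsilon$ be the projection of $V$ onto $\fj V$ along the subspace killed by $\fj$. It is a non-zero central idempotent of $\cC$.

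We need the following consequence of Abe's crystalline companions, proved by Drinfeld and Kedlaya \cite[Thm.~1.3.3]{DK}. Let $\cF$ be a lisse $\bar\QQ_\ell$-sheaf with algebraic Frobenius eigenvalues on a smooth irreducible variety over $\FF_q$. Fix a $p$-adic valuation $w$ of $\bar\QQ$ with $w(q)=1$. The \emph{slopes} of $\cF$ at a closed point $x$ are the numbers $w(\alpha)/\deg x$, where $\alpha$ runs through the eigenvalues of the geometric Frobenius at $x$. Then there is a non-empty set of closed points, which meets each curve in an open subset, at all of which the largest slope takes its maximal value. Any two closed points of a quasi-projective irreducible variety lie on an irreducible curve. So, on such a variety, two sheaves attain their maximal slopes at a common closed point.

\begin{Prop}\label{Pr-rigid}
We have $\varepsilon\in\End(\cY)_\QQ$ and $\varepsilon\,\cC=\varepsilon\End(\cY)\otimes\QQ_\ell$.
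\end{Prop}

\begin{proof}
Recall that $1+N$ is the inertia generator at a cusp $y$ of one curve $C_n$. We descend $X^\circ$, $\cY$, $C_n$, $x_n$, and $y$ to a finite field $\FF_q$. The arithmetic fundamental group of $X^\circ$ acts on $V$ and normalizes $\fg$. We enlarge $\FF_q$ so that this group preserves each simple ideal of $\fg\otimes\bar\QQ_\ell$, and so that the torus of the reduction of $Y_n$ at $y$ is split. Let $\phi$ be a geometric Frobenius element at $y$. By (P4) we have $\phi N\phi^{-1}=q^{-1}N$, and $\phi$ acts on $NV$ by the scalar $q^{-1}$.

\smallskip
\emph{Step 1.} Let $\fg_1$ be a simple ideal of $\fj\otimes\bar\QQ_\ell$, viewed as a lisse subsheaf of $\End(V)\otimes\bar\QQ_\ell$. We show that, for each $w$, it has slope $1$ at some closed point.

The slopes of $\End(V)$ are differences of Newton slopes of abelian varieties. They lie in a finite subset of $[-1,1]$. The Killing form makes $\fg_1$ self-dual, so it suffices to find the slope $-1$.

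Let $\cF$ be the projection to $\fg_1$ of the Lie algebra of the Zariski closure of $H_n$, with scalars extended to $\bar\QQ_\ell$. This is a lisse subsheaf of $\fg_1$ on $C_n^\circ$. It has no geometric invariants or coinvariants, because that Lie algebra is semisimple. The projection of $N$ to $\fg_1$ is non-zero by the definition of $\fj$. It lies in $\cF$, it is fixed by the inertia group at $y$, and $\phi$ multiplies it by $q^{-1}$. As $\cF$ has no geometric invariants, the inertia invariants at $y$ embed in $H^1_c(C^\circ_{n,k},\cF)$. By the trace formula,
$$
L(\cF,t)=\det\big(1-t\phi\mid H^1_c(C^\circ_{n,k},\cF)\big),
$$
and this polynomial vanishes at $t=q$. If all slopes of $\cF$ were greater than $-1$, the Euler product for $L(\cF,t)$ and its inverse would both converge $w$-adically at $t=q$. This is impossible.

\smallskip
\emph{Step 2.} We show that the ideal complementary to $\fj$ in $\fg$ kills $\fj V$. Otherwise some irreducible $\fg$-submodule of $V\otimes\bar\QQ_\ell$ is acted on non-trivially both by a simple ideal $\fg_1$ as in Step 1 and by another simple ideal $\fg_2$. Such a submodule is a tensor product of representations of the simple ideals. Hence multiplication gives an injection of lisse sheaves
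$$
\fg_1\otimes\fg_2\to\End(V)\otimes\bar\QQ_\ell.
$$
Take a closed point where $\fg_1$ and $\fg_2$ both attain their maximal slopes. The maximal slope of $\fg_1$ is $1$, and the sum of the two is at most $1$. Thus all slopes of $\fg_2$, at all closed points, are at most $0$. By self-duality they are $0$.

This holds for every $w$. The Frobenius eigenvalues of $\fg_2$ are ratios of Frobenius eigenvalues of an abelian variety. So they have bounded degree, they are units away from $p$, and they have absolute value $1$ at the archimedean places. Being units at $p$ as well, they are roots of unity of bounded order. By Chebotarev's theorem, a fixed power of every element of $\Pi$ acts unipotently on $\fg_2$. But $\Pi$ has Zariski dense image in the adjoint group of $\fg_2$. This is a contradiction.

\smallskip
\emph{Step 3.} By Step 2, the algebra $\varepsilon\,\cC$ commutes with $\fg$, hence with $\Pi$. It preserves $NV$. It acts faithfully on $NV$, because the $\Pi$-translates of $NV$ span $\fj V$. The element $\phi$ normalizes $\varepsilon\,\cC$ and acts on $NV$ by a scalar. So $\phi$ commutes with $\varepsilon\,\cC$. As $\phi$ and $\Pi$ topologically generate the arithmetic monodromy group, (P3) gives
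$$
\varepsilon\,\cC\subseteq\End(\cY)\otimes\QQ_\ell\subseteq\cC.
$$
This proves the second assertion.

The kernel of the action of $\End(\cY)\otimes\QQ_\ell$ on $NV$ is the ideal generated by $1-\varepsilon$. By (P4), this action comes from the action of $\End(\cY)$ on the cocharacter lattice of a torus. Hence the ideal is defined over $\QQ$, and so is its unit element $1-\varepsilon$.
\end{proof}

\subsection{Bounded discriminants}

\begin{Thm}\label{Th-ratio}
For given $p$, $g$, and $\kappa$ there exists an integer $d\ge1$ with the following property. Let $A$ be a semistable abelian variety of dimension at most $g$ over a global function field of characteristic $p$. If $s(A)>0$ and $h(A)\le\kappa s(A)$, then $\End(A)_\QQ$ has a non-zero $d$-bounded central idempotent.
\end{Thm}

\begin{proof}
Otherwise there are such varieties $A_n$ over fields $K_n$, all of one dimension, such that $\End(A_n)_\QQ$ has no non-zero $n!$-bounded central idempotent. Put $B_n=(A_n\times A_n^t)^4$ and $K_n'=K_n(B_n[\ell])$. The group $\Gamma_n={\rm Gal}(K_n'/K_n)$ has bounded order. Let $C_n$ be the curve over $k$ with function field $K_n'k$, and let $Y_n$ be the base change of $B_n$ to this field. By (P2) and (P5), $Y_n$ defines a map $x_n:C_n\to\bar\cM$. It has at least $s(A_n)$ cusps, and $\deg x_n^*\lambda\le8|\Gamma_n|h(A_n)$. So Section \ref{Se-cusps} applies.

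Let $R_n=\End(Y_n)$. By Corollary \ref{Co-commutant} we can assume that
$$
\End(\cY)\subseteq R_n\subset\cC.
$$
By Proposition \ref{Pr-rigid}, the element $\varepsilon$ is a central idempotent of $R_{n,\QQ}$, and $\varepsilon R_{n,\QQ}=\varepsilon\End(\cY)_\QQ$. Consider the lattice $\Lambda=\End(\cY)\cap\varepsilon\End(\cY)_\QQ$ in this algebra, and its dual $\Lambda^\vee$ for the trace form. Let $d_0$ be the exponent of $\Lambda^\vee/\Lambda$. As $\Lambda\subseteq R_n$, we have $\varepsilon R_n^\vee\subseteq\Lambda^\vee$. Thus $\varepsilon$ is $d_0$-bounded for $R_n$, and $d_0$ does not depend on $n$.

It remains to descend to $A_n$. We drop the index $n$. By (P2), the ring $R$ is the geometric endomorphism ring of $B$, and $\Gamma$ acts on it with invariants $\End(B)$. The conjugates $\varepsilon_1,\dots,\varepsilon_t$ of $\varepsilon$ are $d_0$-bounded. In particular, $d_0\varepsilon_j\in R$. Hence the $\Gamma$-invariant central idempotent
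$$
\bar\varepsilon=1-\prod_i(1-\varepsilon_i)=\sum_i\varepsilon_i\prod_{j<i}(1-\varepsilon_j)
$$
is $d_0^{|\Gamma|}$-bounded.

Let $\iota\in R^\Gamma$ be the projection onto the first factor of $B$. Then $R_0=\End(A)$ equals $\iota R^\Gamma\iota$. For $x\in R_0^\vee$ and $r\in R$ we have
$$
|\Gamma|\tr(xr)=\tr\Big(x\cdot\iota\sum_{\sigma\in\Gamma}\sigma(r)\,\iota\Big)\in\ZZ.
$$
So $|\Gamma|R_0^\vee\subseteq R^\vee$, and the central idempotent $\bar\varepsilon\iota$ of $R_{0,\QQ}$ is $|\Gamma|d_0^{|\Gamma|}$-bounded. It is non-zero because $B$ is isogenous to $A^8$. For large $n$ this contradicts the choice of $A_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-end}]
We use induction on $g$, the case $g=0$ being trivial. We can replace $A$ by the source of a purely inseparable isogeny onto it. Thus we can assume that $h(A)$ satisfies the bound of Theorem \ref{Th-height}. If $s(A)=0$, then (P1) leaves finitely many possibilities for $A$, and there is nothing more to prove.

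Let $s(A)>0$. Then $h(A)\le\kappa s(A)$ with $\kappa=g(g+1)p^g(2\gamma+1)$. Let $d$ and a non-zero $d$-bounded idempotent be given by Theorem \ref{Th-ratio}, and let $A_1,A_2\subseteq A$ be as in Lemma \ref{Le-delta} (b). We have $\dim A_2<g$. By induction there is a purely inseparable isogeny $A_2'\to A_2$ such that $\delta(A_2')$ divides $d(K,g-1)$.

Consider the isogeny $u:A_1\times A_2'\to A$. The geometric points of its kernel are killed by $d$. Put
$$
A'=(A_1\times A_2')/(\Ker u)[d].
$$
The kernel of $A'\to A$ has no non-zero geometric point, so this isogeny is purely inseparable. We have $\End(A_1\times A_2')=\End(A_1)\times\End(A_2')$. By Lemma \ref{Le-delta}, the number $\delta(A')$ divides $d^3\,d(K,g-1)$.

If every simple factor of $A$ has a bad place, then the case $s=0$ does not occur for a non-zero variety in this induction. The bound then depends only on $p$, $g$, and $\gamma$.
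\end{proof}

\section{Homomorphisms of truncations}\label{Se-hom}

We first restate Theorem \ref{Th-end} in terms of Galois-stable lattices.

\begin{Prop}\label{Pr-lattice}
For each $g$ there exists an integer $c=c(K,g)\ge0$ with the following property. Let $A$ be semistable over $K$ of dimension at most $g$, and let $T\subset T_pA\otimes\QQ$ be a $G_K$-stable lattice. Then $\End(A)\otimes\QQ_p$ has a maximal order $\cO$ such that $p^c\cO T\subseteq T$.
\end{Prop}

\begin{proof}
By Lemma \ref{Le-lattice} we can assume that $T=T_pA$. A purely inseparable isogeny does not change $T_p$. So by Theorem \ref{Th-end} we can also assume that $\delta(A)$ divides $d=d(K,g)$. A maximal order containing $R=\End(A)$ lies in $R^\vee\subseteq d^{-1}R$. Its $p$-adic completion has the required property, where $p^c$ is the $p$-part of $d$.
\end{proof}

\begin{Lemma}\label{Le-order}
Let $\cO$ be a maximal order in a semisimple $\QQ_p$-algebra, and let $T^*$ be an $\cO$-lattice. Let $\alpha,\pi\in\cO[1/p]$ satisfy $\alpha T^*\subseteq\pi T^*$. Then there exists $\sigma\in\cO$ such that $\alpha=\pi\sigma$ on $T^*$.
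\end{Lemma}

\begin{proof}
We have $\cO=\prod_i\End_{\Delta_i}(P_i)$, where $\Delta_i$ is the maximal order of a division algebra and $P_i$ is free over $\Delta_i$. Moreover, $T^*\cong\bigoplus_iP_i^{a_i}$ for some $a_i\ge0$; see \cite[Sects.~17 and 18]{Re}. If $a_i>0$, then $\alpha P_i\subseteq\pi P_i$, and $\alpha$ lifts through the $\Delta_i$-linear surjection $\pi:P_i\to\pi P_i$. On the other factors we take $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-lift}]
Let $c=c(K,3g)$ and $e=2c$. We view $f$ as a map $T_pA\to T_pB/p^{n+e}T_pB$. Consider the $G_K$-stable lattice
$$
T=\{(x,y,x')\in T_pA\oplus T_pB\oplus T_pA\mid y\equiv f(x)\bmod p^{n+e}\}.
$$
Let $\cO\subset\End(A\times B\times A)\otimes\QQ_p$ be given by Proposition \ref{Pr-lattice}, and put $T^*=\cO T$. Then $p^cT^*\subseteq T\subseteq T^*$.

Define $\pi(x,y,x')=(0,0,x)$ and $\iota(x,y,x')=(0,0,x')$. We have $\pi T=\iota T$, so $p^c\iota T^*\subseteq\pi T^*$. By Lemma \ref{Le-order} there is an element $\sigma\in\cO$ with $\pi\sigma=p^c\iota$ on $T^*$. The map $p^c\sigma$ preserves $T$. For $x\in T_pA$ we have
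$$
p^c\sigma(0,0,x)=(p^{e}x,\varphi(x),*),
$$
where $\varphi\in\Hom(A,B)\otimes\QQ_p$ is a matrix entry of $p^c\sigma$. By the definition of $T$, we get $\varphi(x)\in T_pB$ and $\varphi(x)\equiv p^ef(x)\bmod p^{n+e}$. Hence $p^{-e}\varphi$ maps $T_pA$ into $T_pB$ and agrees with $f$ modulo $p^n$. These conditions are open, and $\Hom(A,B)[1/p]$ is dense in $\Hom(A,B)\otimes\QQ_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co-primitive}]
If $A[p^i]/G$ is infinitesimal, then the isogeny $A/G\to A$ induced by $p^i$ is purely inseparable. As $A$ is primitive, this forces $G=A[p^i]$. Thus a homomorphism from $A[p^i]$ to a finite group scheme is zero as soon as it kills $A[p^i](\bar K)$.

Let $f:A[p^{n+e}]\to B[p^{n+e}]$ be a homomorphism. Apply Theorem \ref{Th-lift} to its effect on points, and write $\psi=p^{-i}\psi_0$ with $\psi_0\in\Hom(A,B)$. Then $\psi_0$ kills $A[p^i](\bar K)$, hence $A[p^i]$. So $\psi\in\Hom(A,B)$. Likewise $\psi-f$ kills $A[p^n](\bar K)$, hence $A[p^n]$. This proves the non-trivial implication.

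If $n=1$ and $f$ is an isomorphism, then $\psi$ induces an isomorphism $A[p]\to B[p]$. Thus $\psi$ is an isogeny of degree prime to $p$.
\end{proof}

\begin{Example}\label{Ex}
Let $E$ be a non-isotrivial semistable elliptic curve over $K$, and let $E_i=E^{(p^i)}$. For $i\ge n$, the group $E_i[p^n]$ is the product of $\Ker F^n$ and $\Ker V^n$. The second factor is \'etale, with Galois module $E[p^n](\bar K)$, and the first is its Cartier dual. Hence $E_n[p^n]\cong E_{n+1}[p^n]$. Isogenies of degree prime to $p$ preserve the height, and $h(E_i)=p^ih(E)>0$. Therefore $n_{E_n}>n$. We also have $\delta(E\times E_n)=2p^n$, so the isogeny in Theorem \ref{Th-end} cannot be omitted.
\end{Example}

\begin{proof}[Proof of Theorem \ref{Th-traces}]
Let $T=T_p(A\times B)$, of rank $r\le2g$. Let $\mathcal R$ be the image of $\ZZ_p[G_K]$ in $\End_{\ZZ_p}(T)$. Fix a simple abelian variety $S$ of positive $p$-rank, and let $\varepsilon$ be the projection onto the $S$-isotypic part.

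Under left multiplication by $G_K$ we have $\End_{\ZZ_p}(T)\cong T_p((A\times B)^r)$. For each $n$, the submodule $\mathcal R+p^n\End_{\ZZ_p}(T)$ is a $G_K$-stable lattice. A central idempotent lies in every maximal order. So by Proposition \ref{Pr-lattice} this lattice is stable under $p^c\varepsilon$, where $c=c(K,4g^2)$. It contains $1$. Letting $n$ grow, we find that $p^c\varepsilon\in\mathcal R$.

Choose $m$ with $p^{m-c}>g$. At all but finitely many places $v$, the reduction of $A$ has the same $p$-rank as $A$. The eigenvalues of the arithmetic Frobenius on $T_pA$ are then the unit Frobenius eigenvalues of the reduction. The valuations of the other eigenvalues tend to infinity with $\deg v$. So the trace of Frobenius on $T_pA$ is congruent to $a_v(A)$ modulo $p^m$ for all but finitely many $v$. The same holds for $B$.

By Chebotarev's theorem, the characters of $T_pA$ and $T_pB$ are therefore congruent modulo $p^m$. Evaluating them on $p^c\varepsilon\in\mathcal R$ gives
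$$
p^c\dim\varepsilon(T_pA\otimes\QQ)\equiv p^c\dim\varepsilon(T_pB\otimes\QQ)\bmod p^m.
$$
Both dimensions are at most $g$, so they are equal. Each is the multiplicity of $S$ times the $p$-rank of $S$.
\end{proof}

\section{Boundedness of isogeny cutoffs}\label{Se-cutoff}

It remains to treat the factors of $p$-rank zero.

\begin{Lemma}\label{Le-zero}
A semistable abelian variety of $p$-rank zero over $K$ has good reduction everywhere. Those of dimension at most $g$ lie in finitely many isogeny classes.
\end{Lemma}

\begin{proof}
The $p$-operation on $\Lie\cA$ is nilpotent at the generic point, hence on every fibre. So no fibre of $\cA$ contains a non-trivial torus. The second assertion follows from Theorem \ref{Th-height} and (P1).
\end{proof}

We fix $g$ and put $r=(2g)!$. Let $A$ be an abelian variety over $K$ of dimension at most $g$. Let $M$ be the contravariant Dieudonn\'e module of $A_{\bar K}[p^\infty]$. The group $G_K$ acts on $M$ semilinearly and commutes with $F$. Put
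$$
P(A)=\bigoplus_{j=0}^r\{x\in M\mid F^rx=p^jx\}.
$$
By the Dieudonn\'e--Manin classification, $P(A)$ is a free $W(\FF_{p^r})$-module of finite rank, and $P(A)\otimes_{W(\FF_{p^r})}W(\bar K)[1/p]=M[1/p]$. For $i\ge0$ and $\sigma\in G_K$ we define
$$
t_A(i,\sigma)=\tr_{\ZZ_p}(F^i\sigma\mid P(A))\in\ZZ_p.
$$
The function $t_A$ is invariant under isogenies and additive in products.

\begin{Lemma}\label{Le-character}
Let $A$ and $B$ be abelian varieties over $K$ of dimension at most $g$.

\smallskip
(a) If $t_A=t_B$, then $A$ and $B$ are isogenous.

\smallskip
(b) If $m>g$ and $A[p^m]\cong B[p^m]$, then $t_A\equiv t_B\bmod p^{m-g}$.
\end{Lemma}

\begin{proof}
(a) For all but finitely many places $v$, the variety $A$ has good reduction $A_v$ with the same Newton polygon as $A$. By \cite[Cor.~3.2]{OZ}, a $p$-divisible group over $k[[t]]$ with constant Newton polygon becomes isogenous to a constant one over the integral closure of $k[[t]]$ in an algebraic closure of $k((t))$. Hence specialization identifies $P(A)\otimes\QQ$ with the analogous space for $A_v$. This identification is compatible with $F$ and with the decomposition group.

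Let $p^i$ be the order of the residue field, and let $\sigma_v$ be a geometric Frobenius element. Then $F^i\sigma_v$ acts as the Frobenius endomorphism of $A_v$. This map is $W(\FF_{p^r})$-linear with trace $a_v(A)$. Thus $t_A(i,\sigma_v)=r\,a_v(A)$. If $t_A=t_B$, then $a_v(A)=a_v(B)$ for all but finitely many $v$. Chebotarev's theorem and (P3) show that $A$ and $B$ are isogenous.

(b) We use \cite[Prop.~9.20]{LNV}. It states that, for $p$-divisible groups of height at most $2g$ over an algebraically closed field, a homomorphism between the truncations of level $n$ lifts to the $p$-divisible groups if it lifts to level $n+g$. So there is a homomorphism $u:A_{\bar K}[p^\infty]\to B_{\bar K}[p^\infty]$ which agrees with the given isomorphism on the $p^{m-g}$-torsion. It is an isomorphism, since it is one on the $p$-torsion.

The restriction of $u$ to the $p^{m-g}$-torsion is defined over $K$. Hence, for $\sigma\in G_K$, the homomorphism $\sigma(u)-u$ is divisible by $p^{m-g}$. Thus $u$ induces an isomorphism $P(B)/p^{m-g}\cong P(A)/p^{m-g}$ which commutes with $F$ and with $G_K$.
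\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-cutoff}]
By Lemmas \ref{Le-zero} and \ref{Le-character} (a), there is an integer $m_0\ge1$ with the following property: two semistable abelian varieties of $p$-rank zero and dimension at most $g$ are isogenous if their functions $t$ are congruent modulo $p^{m_0}$. Let $e=e(K,g)$, and put
$$
m=\max\{e+1,\ g+m_0\}.
$$

Suppose that $A[p^m]\cong B[p^m]$. Up to isogeny we write $A$ as $A_+\times A_0$, where $A_0$ has $p$-rank zero and each simple factor of $A_+$ has positive $p$-rank. We decompose $B$ in the same way.

By Theorem \ref{Th-lift} with $n=1$, some $\psi\in\Hom(A,B)[1/p]$ induces an isomorphism $T_pA\to T_pB$. It respects isotypic parts. Hence each simple abelian variety of positive $p$-rank has the same multiplicity in $A$ and in $B$, and $A_+$ is isogenous to $B_+$. By Lemma \ref{Le-character} (b) we now have
$$
t_{A_0}=t_A-t_{A_+}\equiv t_B-t_{B_+}=t_{B_0}\bmod p^{m_0}.
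$$
Thus $A_0$ is isogenous to $B_0$, and $A$ is isogenous to $B$.

If all simple factors of $A$ and $B$ have a bad place, then $A_0=B_0=0$ by Lemma \ref{Le-zero}, and $m=e+1$ suffices. Section \ref{Se-hom} applies Theorem \ref{Th-end} only to varieties isogenous to products of copies of $A$ and $B$. So in this case all constants depend only on $p$, $g$, and $\gamma$.
\end{proof}

\end{document}
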